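# The invertible solutions of the constant reflection equation: a proof of the Regelskis–Vlaar conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the invertible solutions of the constant reflection equation, twisted or not, for every semisimple Lie algebra and every faithful finite-dimensional module of its quantum group. Each solution is the image of the universal K-matrix of a unique generalized Satake diagram, with unique parameters satisfying explicit conditions. We also classify the universal K-matrices and their coideal subalgebras. This proves a conjecture of Regelskis and Vlaar. The proof recovers the diagram and the parameters from the asymptotic expansion of the double-row monodromy matrix.

## 1. Introduction

Let $U=U_q(\mathfrak g)$ have universal R-matrix $R$, and let $V,W$ be finite-dimensional modules. The constant reflection equation for a linear map $K:V\to W$ is

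$$R_{21}K_2RK_1=K_1R_{21}K_2R\ :\ V\otimes V\to W\otimes W. \tag{RE}$$

The usual equation has $W=V$. The twisted one has $W=V^\sigma$, on which $u\in U$ acts as $\sigma(u)$ for a diagram automorphism $\sigma$.

**Known constructions.** The quantum symmetric pairs of Letzter [Le] and Kolb [Ko] have universal K-matrices, which solve (RE) in all modules (Bao–Wang [BW], Balagović–Kolb [BK]). Regelskis and Vlaar [RV] extended this to generalized Satake diagrams. General parameters are treated in [AV, KY].

**The problem.** Regelskis and Vlaar conjectured the converse [RV, Conjecture 1]:

1. Every invertible solution in the vector representation (the smallest fundamental one in exceptional types) is proportional to the image of such a universal K-matrix.
2. Every quasitriangular coideal subalgebra of $U$ comes from a generalized Satake diagram.

They also predicted the exact parameter set, including special values found by Baseilhac and Belliard [BB].

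**Known classifications.** For the vector representation in type A, the untwisted equation was solved by Mudrov [M]; for the twisted one see [RV2] and Algethami–Mudrov [AM]. Regelskis and Vlaar checked part 1 by computation for $B_n,C_n,D_n$ with $n\le4$ and for $G_2$. The orthogonal and symplectic classification is described as unknown in [AMS], and the recent paper [RS] treats small dimensions.

**What is new.** Theorem 2 proves part 1 in all types, with the predicted parameters. It goes beyond the conjecture: $V$ is any faithful module, and no relation between $V$ and $W$ is assumed. Theorem 3 classifies universal K-matrices and proves part 2, up to the necessary adjunction of Cartan elements. Singular solutions, spectral parameters and roots of unity are not treated.

**Method.** Doikou [D], following Delius and MacKay [DM], expands the double-row monodromy matrix of the open XXZ chain in the principal gradation. The first correction yields boundary charges, and the reflection equation says that $K$ intertwines them. There $K$ is known. We apply the expansion to an unknown $K$. The main step is to show that $K$ itself determines a gradation in which its leading term is invertible (§4). The first correction then yields the generators of a quantum symmetric pair (§5).

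## 2. Notation and results

### Conventions

The field $\Bbbk$ is algebraically closed of characteristic $0$, and $q\in\Bbbk^\times$ is not a root of unity. Fix a homomorphism $r\mapsto q^r$ on $\mathbb Q$.

Let $\mathfrak g$ be semisimple, with simple roots $\alpha_i$ ($i\in I$), root lattice $Q$, positive cone $Q^+$ and weight lattice $P$. Put $\mathfrak h=\mathbb QP$, with short roots of squared length $2$, and

$$a_{ij}=\frac{2(\alpha_i,\alpha_j)}{(\alpha_i,\alpha_i)},\qquad q_i=q^{(\alpha_i,\alpha_i)/2},\qquad \eta_i=q_i-q_i^{-1}.$$

The algebra $U$ has generators $E_i,F_i,k_\mu$ ($\mu\in\mathfrak h$). We write $k_i=k_{\alpha_i}$, so that $[E_i,F_i]=(k_i-k_i^{-1})/\eta_i$ and

$$\Delta E_i=E_i\otimes1+k_i\otimes E_i,\qquad \Delta F_i=F_i\otimes k_i^{-1}+1\otimes F_i .$$

The Serre polynomial is $S_{ij}(x,y)=\sum_l(-1)^l{1-a_{ij}\brack l}_{q_i}x^{1-a_{ij}-l}yx^l$.

Modules are finite-dimensional of type 1. An element of $U$ that kills all modules is zero. Infinite sums are read as operators on modules. A module is *faithful* if its weights span $\mathfrak h$; then no $E_i$ or $F_i$ acts as zero.

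A linear map between modules has *weight* $\delta$ if it adds $\delta$ to weights. It is *raising* (or *lowering*) if its weight components lie in $Q^+$ (or $-Q^+$). We say that $K$ *intertwines* $u\in U$ if $Ku=uK$.

We use three standard facts; see [J, Ch. 6–8], [Lu], [BK, §§2–3] and [Ko, §3].

**(F1)** $R=\kappa\Xi$, where $\kappa$ acts on weights $(\mu,\nu)$ by $q^{(\mu,\nu)}$ and

$$\Xi=\sum_{\beta\in Q^+}\Xi_\beta,\qquad \Xi_\beta\in U^-_{-\beta}\otimes U^+_\beta,\qquad \Xi_0=1,\qquad\Xi_{\alpha_i}=\eta_iF_i\otimes E_i.$$

It satisfies $R\Delta=\Delta^{\rm op}R$, $(\Delta\otimes1)R=R_{13}R_{23}$ and $(1\otimes\Delta)R=R_{13}R_{12}$. The Chevalley involution sends $R$ to $R_{21}$, while diagram and torus automorphisms fix it. (Using $R_{21}^{-1}$ instead of $R$ replaces solutions by their inverses.)

**(F2)** For $X\subset I$, let $U_X$, $Q_X$, $w_X$ be the corresponding subalgebra, root lattice and longest element. Put $\Xi_X=\sum_{\beta\in Q_X}\Xi_\beta$. Lusztig's braid operator $T_X$ of $w_X$ sends weight $\nu$ to $w_X\nu$, and

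$$\Delta T_X=(T_X\otimes T_X)\,\Xi_X.$$

For $j\in X$ and $\alpha_{j'}=-w_X\alpha_j$, the automorphism $\operatorname{Ad}T_X$ sends $E_j\mapsto-F_{j'}k_{j'}$ and $F_j\mapsto-k_{j'}^{-1}E_{j'}$. For $i\notin X$, it and its inverse send $E_i$ into $U^+$ and $F_i$ into $U^-$. They fix both if $w_X\alpha_i=\alpha_i$.

**(F3)** For $x\in U^+_\beta$ define $\partial_ix,\partial_i'x\in U^+_{\beta-\alpha_i}$ by

$$[x,F_i]=k_i\,\partial_i(x)-\partial_i'(x)\,k_i^{-1}.$$

These are Lusztig's skew derivations, rescaled. We have $\partial_i\partial_j'=\partial_j'\partial_i$ and

$$\partial_i(xy)=\partial_i(x)y+k_i^{-1}xk_i\,\partial_i(y),\qquad \partial_i'(xy)=x\,\partial_i'(y)+\partial_i'(x)\,k_i^{-1}yk_i .$$

Up to nonzero scalars, the components of $\Delta x$ with second, respectively first, factor of weight $\alpha_i$ are $k_i\partial_ix\otimes E_i$ and $E_ik_{\beta-\alpha_i}\otimes\partial_i'x$. For a word of weight $\beta$ in the alphabet $I$, put

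$$\hat x(i_1\cdots i_n)=\partial_{i_n}\cdots\partial_{i_1}x=\partial'_{i_1}\cdots\partial'_{i_n}x .$$

Then $x\mapsto\hat x$ identifies $U_\beta^+$ with the linear forms on the weight-$\beta$ part of the free algebra that vanish on the Serre ideal.

### Data

A *datum* $\mathcal D=(X,\tau,c,s)$ consists of the following.

- A subset $X\subset I$ and a diagram automorphism $\tau$ with $\tau^2=1$ and $\tau\alpha_j=-w_X\alpha_j$ for $j\in X$. Put $\theta=-w_X\tau$ and $I_{\rm ns}=\{i:\theta\alpha_i=-\alpha_i\}$.
- Scalars $c_i\ne0$ for $i\notin X$. We set $c_j=-q_j^{-1}$ for $j\in X$.
- Scalars $s_i$, equal to zero for $i\notin I_{\rm ns}$.

It is *admissible* if, for all $i\neq j$:

- **(A1)** If $j\in X$ and $\theta\alpha_i=-\alpha_i-\alpha_j$, then $a_{ij}\neq-1$.
- **(A2)** If $\theta\alpha_i=-\alpha_j$ and $a_{ij}=0$, then $c_i=c_j$.
- **(A3)** If $i,j\in I_{\rm ns}$ and $a_{ij}$ is odd, then
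$$s_j\prod_{r\text{ odd},\ 1\le r\le-a_{ij}}\Big((2-q_i^r-q_i^{-r})s_i^2-[r]_{q_i}^2c_i\Big)=0 .$$

Condition (A1) says that $(X,\tau)$ is a generalized Satake diagram. Conditions (A2) and (A3) are those predicted in [RV], whose parameter $\gamma_i$ is $q_i^{-1}c_i$ for $i\in I_{\rm ns}$.

Let $\mathfrak t$ and $\mathfrak a$ be the $+1$ and $-1$ eigenspaces of $\theta$. Let $g$ act on weight $\nu$ by $q^{(\nu,\theta\nu)/2}$, and let $\kappa_\theta$ act on weights $(\mu,\nu)$ by $q^{(\theta\mu,\nu)}$. Put $t=gT_X$ and $R_\theta=\kappa_\theta\Xi_X$. By (F2),

$$\Delta t=(t\otimes t)R_\theta. \tag{1}$$

This holds for any orthogonal involution $\theta$ fixing $Q_X$. Define automorphisms of $U$ by

$$\omega:\ F_i\mapsto c_iE_{\tau i},\ \ E_i\mapsto c_i^{-1}F_{\tau i},\ \ k_\mu\mapsto k_{-\tau\mu};\qquad \psi=\omega\circ\operatorname{Ad}t,\qquad\varphi=\psi^{-1}.$$

Let $M$ be generated by $U_X$ and $k_{\mathfrak t}=\{k_\gamma:\gamma\in\mathfrak t\}$. Let $B=B_{\mathcal D}$ be generated by $M$ and

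$$B_i=F_i+\psi(F_i)+s_ik_i^{-1}\qquad(i\notin X).$$

These are the Letzter–Kolb generators. Put $B_j=F_j$ for $j\in X$.

Let $\tau_0=-w_I$, $\sigma=\tau_0\tau$ and $R^\sigma=(\sigma\otimes1)R$. Let $t_I$ be $t$ for $X=I$. Choose a character $\chi$ of $P$, acting on weight spaces, with $\operatorname{Ad}(\chi t_I)\circ\omega^{-1}=\sigma$. This is possible because $\operatorname{Ad}t_I\circ\omega^{-1}$ sends $E_i$ and $F_i$ to mutually inverse multiples of $E_{\sigma i}$ and $F_{\sigma i}$ (see §3).

### Results

**Theorem 1.** Let $\mathcal D$ be admissible. There is a unique $\Upsilon=\sum_{\beta\in Q^+\cap\mathfrak a}\Upsilon_\beta$, with $\Upsilon_\beta\in U_\beta^+$ and $\Upsilon_0=1$, such that $\Upsilon b=\varphi(b)\Upsilon$ for all $b\in B$. The element $\mathcal K=\mathcal K_{\mathcal D}=\chi\,t_I\,t\,\Upsilon$ satisfies $\mathcal Kb=\sigma(b)\mathcal K$ for $b\in B$, and

$$\Delta\mathcal K=R_{21}\mathcal K_2R^\sigma\mathcal K_1. \tag{2}$$

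Theorem 1 is essentially known [BK, AV, KY]. We include a proof to cover exactly our parameter set. The next two theorems are new.

**Theorem 2.** Let $V$ be a faithful module and $W$ any module. An invertible map $K:V\to W$ solves (RE) if and only if

$$K=A\circ\mathcal K_{\mathcal D}|_V$$

for an admissible datum $\mathcal D$ and a module isomorphism $A:V^\sigma\to W$. The datum is determined by $K$.

For irreducible $V$, the map $A$ is unique up to a scalar, so this proves part 1 of the conjecture. In type $D_n$ the vector representation is isomorphic to its twist by a diagram involution, and the conjecture must be read with this identification.

A *universal K-matrix* is an invertible natural operator $\mathcal K$ on modules satisfying (2) for some diagram automorphism $\sigma$. Its *charges* are the entries of the matrices $(R^\sigma)_{21}\mathcal K_2R\in U\otimes\operatorname{End}N$, for all modules $N$. A right coideal subalgebra $B'$ is *quasitriangular* for $\mathcal K$ if it contains the charges and $\mathcal Kb=\sigma(b)\mathcal K$ for all $b\in B'$.

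**Theorem 3.**

(a) The universal K-matrices are exactly the elements $\zeta\mathcal K_{\mathcal D}$, with $\mathcal D$ admissible and $\zeta$ a character of $P/Q$.

(b) $B_{\mathcal D}$ is the largest right coideal on which $\mathcal K_{\mathcal D}b=\sigma(b)\mathcal K_{\mathcal D}$. It is generated by the charges and $k_{\mathfrak t}$.

Hence every quasitriangular coideal subalgebra $B'$ lies in some $B_{\mathcal D}$ and generates it together with $k_{\mathfrak t}$.

One has to adjoin $k_{\mathfrak t}$, because the charges alone already generate a quasitriangular subalgebra. If the charges are only required to lie in a completion of $B'$, the same proof gives the last assertion after completion.

## 3. Properties of $\psi$

Fix a datum, not necessarily admissible. Let $\deg$ be the linear form on $\mathfrak h$ equal to $1$ on $\alpha_i$ for $i\notin X$ and to $0$ on $Q_X$. Then $\deg\circ\,\theta=-\deg$, so $\deg$ vanishes on $\mathfrak t$. The *degree* of an operator is the degree of its weight.

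For $x$ of weight $\beta$ we have $gxg^{-1}=q^{(\beta,\theta\beta)/2}xk_{\theta\beta}$. With (F2), this shows that $\operatorname{Ad}t$ sends $F_j\mapsto-q_j^{-1}E_{\tau j}$ and $E_j\mapsto-q_jF_{\tau j}$ for $j\in X$. Thus $\psi$ fixes $M$ pointwise, and $\psi(k_\mu)=k_{\theta\mu}$. For $i\notin X$ it gives

$$\psi(F_i)\in U^+_{-\theta\alpha_i}k_i^{-1},\qquad\varphi(F_i)\in k_iU^+_{-\theta\alpha_i}.$$

If moreover $w_X\alpha_i=\alpha_i$, then $\psi(F_i)=q^{-(\alpha_i,\alpha_{\tau i})/2}c_iE_{\tau i}k_i^{-1}$.

We may therefore define $Z_i,Z_i'\in U^+$ by

$$B_i=F_i+Z_ik_i^{-1},\qquad\varphi(B_i)=F_i+k_iZ_i' .$$

They vanish for $i\in X$. For $i\notin X$, each is $s_i$ plus a nonzero element of weight $-\theta\alpha_i$.

The automorphism $\omega$ reverses the coproduct and sends $R$ to $R_{21}$. So (1) gives

$$\Delta\varphi(u)=R_\theta^{-1}(\varphi\otimes\varphi)(\Delta^{\rm op}u)R_\theta,\qquad(\varphi\otimes\varphi)(R_{21})=(R_\theta)_{21}RR_\theta^{-1}. \tag{3}$$

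**Lemma 4.**

(a) $B$ is a right coideal, and $\partial_jZ_i=\partial_j'Z_i'=0$ for $j\in X$.

(b) For all $i,j$, the elements $k_i\partial_i(Z_j)k_j^{-1}$ and $k_i\partial_j'(Z_i')k_j^{-1}$ are equal to one element $m_{ij}\in M$.

*Proof.* (a) Let $i\notin X$. By (3),

$$\Delta^{\rm op}\psi(F_i)=(\psi\otimes\psi)\big(R_\theta(1\otimes F_i+F_i\otimes k_i^{-1})R_\theta^{-1}\big).$$

Since $F_i$ commutes with $U_X^+$, the first term is $k_i^{-1}\otimes\psi(F_i)$. The second lies in $U\otimes M$, because $\alpha_i+\theta\alpha_i+Q_X\subset\mathfrak t$. Thus

$$\Delta\psi(F_i)\in\psi(F_i)\otimes k_i^{-1}+M\otimes U.$$

So $\Delta B_i\in B_i\otimes k_i^{-1}+M\otimes U$, and (F3) gives $\partial_jZ_i=0$.

Similarly, $\varphi(F_i)$ commutes with $U_X^+$. By (3), $\Delta\varphi(F_i)$ is then $k_{\alpha_i-\theta\alpha_i}\otimes\varphi(F_i)$ plus terms with second factor of degree $0$. Hence $\partial_j'Z_i'=0$.

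(b) By (a) and by weights, both elements vanish unless $j=\tau i\notin X$. In that case both lie in $M$, since $\alpha_i-\alpha_j\in\mathfrak t$. We have

$$[Z_j,F_i]k_j^{-1}=q^{-(\alpha_i,\alpha_j)}\psi(F_j)F_i-F_i\psi(F_j),$$

and $\varphi$ sends the right side to $-k_i[Z_i',F_j]$. Therefore

$$k_i\partial_i(Z_j)k_j^{-1}-\partial_i'(Z_j)k_{-\theta(\alpha_i+\alpha_j)}=k_i\partial_j'(Z_i')k_j^{-1}-k_ik_j\partial_j(Z_i').$$

Compare the terms whose Cartan factor $k_\mu$ has $\deg\mu=0$. ∎

**Lemma 5.** On a module $N$ there is at most one operator $Y=1+(\text{positive degree})$ with $YB_i=\varphi(B_i)Y$ for all $i\in I$.

*Proof.* Both $B_i$ and $\varphi(B_i)$ have lowest-degree component $F_i$. So the lowest-degree component of a difference of two solutions commutes with every $F_i$. Its weight components are lowest weight vectors of $\operatorname{End}N$. Their weights are antidominant, hence of degree $\le0$. So the difference is zero. ∎

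## 4. The leading term of a solution

In §§4–6, $K:V\to W$ is an invertible solution of (RE) and $V$ is faithful. We construct a datum from $K$.

Let $\mathfrak a\subset\mathfrak h$ be the span of the weights of $K$, and let $\mathfrak t=\mathfrak a^\perp$. Let $\theta$ be $-1$ on $\mathfrak a$ and $+1$ on $\mathfrak t$. Then

$$K\text{ intertwines }k_\gamma\iff\gamma\in\mathfrak t. \tag{4}$$

The space $\operatorname{Hom}(V,W)$ is a module, with

$$E_i\cdot K=E_iK-k_iKk_i^{-1}E_i,\qquad F_i\cdot K=[F_i,K]k_i.$$

Rewrite (RE) as $K_2\,(RK_1R^{-1})=(R_{21}^{-1}K_1R_{21})\,K_2$. In the first factor take the matrix coefficient between $v\in V_\nu$ and $f\in(W_\mu)^*$. This gives $Kx=yK$, where $x$ is raising on $V$, $y$ is lowering on $W$, and by (F1)

$$\begin{aligned}x&=\langle f,Kv\rangle\,k_{\mu-\nu}+\sum_i\eta_i\langle f,[F_i,K]v\rangle\,k_\mu E_ik_{-\nu}+\cdots,\\ y&=\langle f,Kv\rangle\,k_{\nu-\mu}-\sum_i\eta_i\langle f,(E_i\cdot K)v\rangle\,F_ik_{\nu-\mu+\alpha_i}+\cdots.\end{aligned}\tag{5}$$

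The omitted terms have weights $\pm\beta$ with $\beta$ of height at least $2$.

**Lemma 6.** $K=n_-Ln_+^{-1}$, where $n_+$ is raising, $n_-$ is lowering, both have weight-zero component $1$, and $L(V_\nu)=W_{\theta\nu}$ for all $\nu$. In particular, $W$ is faithful.

*Proof.* Consider pairs $(x,y)$ with $Kx=yK$, $x$ raising and $y$ lowering. Require also that, for some function $\xi$ on $\mathfrak h$, their weight-zero components act by $\xi(\nu)$ on $V_\nu$ and by $\xi(\theta\mu)$ on $W_\mu$. Such pairs form a vector space.

For $\gamma\in\mathfrak t$, the pair $(k_\gamma,k_\gamma)$ qualifies, with $\xi=q^{(\gamma,\cdot)}$. For each weight $\delta$ of $K$, (5) supplies a pair with $\xi=q^{(\delta,\cdot)}$, because $\theta\delta=-\delta$. These functions separate the points of $\mathfrak h$. So some linear combination $(x,y)$ has $\xi$ injective on the finite set $\operatorname{wt}V\cup\theta\operatorname{wt}W$.

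Let $\pi_\nu$ be the projection onto $V_\nu$. Let $p_\nu$ be the spectral projection onto the generalized $\xi(\nu)$-eigenspace of $x$. It is a polynomial in $x$, so it is raising with weight-zero component $\pi_\nu$. Hence $n_+=\sum_\nu p_\nu\pi_\nu$ has the required form and maps $V_\nu$ onto that eigenspace.

In the same way we obtain $n_-$, mapping $W_\mu$ onto the generalized $\xi(\theta\mu)$-eigenspace of $y$. Since $K$ matches the generalized eigenspaces of $x$ and $y$, the map $L=n_-^{-1}Kn_+$ has the stated property. ∎

**Lemma 7.** For each $i$, either $\theta\alpha_i\in-Q^+$, or $\theta\alpha_i=\alpha_i$ and $K$ intertwines $E_i$ and $F_i$.

*Proof.* Suppose $\theta\alpha_i\notin-Q^+$. Then $\alpha_i\notin\mathfrak a$. Every pair (5) satisfies

$$L\,(n_+^{-1}xn_+)\,L^{-1}=n_-^{-1}yn_- .\tag{6}$$

Suppose $F_i\cdot K\ne0$, and choose weight vectors with $\langle f,[F_i,K]v\rangle\ne0$. Then $\mu-\nu+\alpha_i\in\mathfrak a$, so $\mu-\nu\notin\mathfrak a$ and $\langle f,Kv\rangle=0$. Thus $x$ has no weight-zero component and has a nonzero component of weight $\alpha_i$. Conjugation by $n_+$ leaves that component unchanged. So the left side of (6) has a nonzero component of weight $\theta\alpha_i$. The right side is lowering, a contradiction.

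If $E_i\cdot K\neq0$, the same argument gives $n_-^{-1}yn_-$ a nonzero component of weight $-\alpha_i$. The raising operator $n_+^{-1}xn_+$ then has one of weight $-\theta\alpha_i$, again a contradiction.

So $E_i$ and $F_i$ kill $K$ in $\operatorname{Hom}(V,W)$. Hence $K$ intertwines $k_i,E_i,F_i$, and $\alpha_i\in\mathfrak t$ by (4). ∎

Put $X=\{i:\theta\alpha_i=\alpha_i\}$, and define $M$, $\deg$, $t$ and $R_\theta$ as before. Then $K$ intertwines $M$.

On $Q/Q_X$, the involution $-\theta$ has a nonnegative integer matrix, which must be a permutation matrix. Hence $\deg\circ\,\theta=-\deg$.

**Proposition 8.** The map $\tau=-\theta w_X$ is a diagram involution. There are scalars $c_i$ as in a datum such that

$$K=K^0Y,\qquad K^0=Jt,\qquad Ju=\omega(u)J\quad(u\in U),$$

where $J$ is invertible, and $Y=1+(\text{positive degree})$ has its weights in $\mathfrak a$. In particular $K^0u=\psi(u)K^0$.

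*Proof.* Let $z$ be a formal variable, and let $z^h$ act on weight $\nu$ by $z^{\deg\nu}$. Put $K(z)=z^{-h}Kz^{-h}$. Since $z^{-h}Lz^{-h}=L$,

$$K(z)=(z^{-h}n_-z^h)\,L\,(z^hn_+^{-1}z^{-h}).$$

This is a polynomial in $z$ whose constant term $K^0$ is invertible. The map $K^0$ intertwines $M$, since $K$ and $z^h$ do.

If $K^0$ has a nonzero block $V_\nu\to W_\mu$, the factorization shows $\mu-\theta\nu\in Q_X\subset\mathfrak t$. Also $\mu-\theta\nu=(\mu-\nu)+(\nu-\theta\nu)\in\mathfrak a$. So $K^0(V_\nu)=W_{\theta\nu}$, and $Y=(K^0)^{-1}K$ has the stated form.

Put $R(z)=\kappa\sum_\beta z^{\deg\beta}\Xi_\beta$. Multiplying (RE) on both sides by $z^{-h}\otimes z^{-h}$ gives

$$R_{21}K_2(z)R(z^2)K_1(z)=K_1(z)R(z^2)_{21}K_2(z)R .$$

Set $z=0$ and use $\kappa\Xi_XK_1^0=K_1^0R_\theta$. We obtain

$$R_{21}(K^0\otimes K^0)R_\theta=(K^0\otimes K^0)(R_\theta)_{21}R.$$

By (1) and $\Delta^{\rm op}(t)R=R\Delta(t)$, the map $J=K^0t^{-1}$ satisfies $R_{21}(J\otimes J)=(J\otimes J)R$. It sends $V_\nu$ to $W_{-\tau\nu}$, and $\tau$ is an orthogonal involution. So $\kappa$ cancels:

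$$(J\otimes J)\,\Xi\,(J\otimes J)^{-1}=\Xi_{21}.$$

The left side has the nonzero component $\eta_iJF_iJ^{-1}\otimes JE_iJ^{-1}$, of weight $(\tau\alpha_i,-\tau\alpha_i)$. Hence $\tau\alpha_i\in Q^+$ for every $i$. An involution preserving $Q^+$ permutes the simple roots, so $\tau$ is a diagram automorphism. By definition it agrees with $-w_X$ on $Q_X$.

The same component now reads $JF_iJ^{-1}\otimes JE_iJ^{-1}=E_{\tau i}\otimes F_{\tau i}$. This defines nonzero $c_i$ with $Ju=\omega(u)J$. For $j\in X$ we get $K^0F_j=-q_j^{-1}c_{\tau j}^{-1}F_jK^0$, which forces $c_{\tau j}=-q_j^{-1}$. ∎

## 5. The boundary charges

Consider the double-row monodromy matrix

$$\mathbb T=R_{21}K_2R\in U\otimes\operatorname{Hom}(V,W).$$

Equation (RE) says exactly that $K$ intertwines its entries. As in [D], we expand it by degree in the second, auxiliary, space.

**Proposition 9.** For $i\notin X$ we have $Y_{\alpha_i}=\eta_is_iE_i$, with $s_i=0$ unless $i\in I_{\rm ns}$. For the resulting datum $\mathcal D=(X,\tau,c,s)$, the map $K$ intertwines $B_{\mathcal D}$.

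*Proof.* Put $\bar\Xi=\Xi\,\Xi_X^{-1}$ and $G=\kappa(\Xi_X)_{21}\kappa_\theta$. Applying $\psi\otimes1$ to the second identity of (3) gives

$$(1\otimes\varphi)(R_{21})=G\,(\psi\otimes1)(\bar\Xi)\,\kappa^{-1}.$$

Therefore

$$\mathbb T=K_2^0\,G\,\mathbb B\,\Xi_X,\qquad\mathbb B=(\psi\otimes1)(\bar\Xi)\cdot\kappa^{-1}Y_2\kappa\cdot\bar\Xi. \tag{7}$$

The matrices $G^{\pm1}$ and $\Xi_X^{\pm1}$ have entries in $M$, since $\nu+\theta\nu+Q_X\subset\mathfrak t$. So $K$ intertwines the entries of $\mathbb B$.

Each of the three factors of $\mathbb B$ is $1$ plus terms of positive auxiliary degree. For $i\notin X$, the component of $\mathbb B$ of auxiliary weight $\alpha_i$ is thus

$$\eta_i\big(F_i+\psi(F_i)\big)\otimes E_i+k_i^{-1}\otimes Y_{\alpha_i}. \tag{8}$$

Apply a linear form on $\operatorname{End}V$ that vanishes on $E_i$. The result is an intertwined multiple of $k_i^{-1}$, which is zero by (4). Hence $Y_{\alpha_i}=\eta_is_iE_i$ for some $s_i$, and (8) equals $\eta_iB_i\otimes E_i$. Finally, $Y_{\alpha_i}\ne0$ requires $\alpha_i\in\mathfrak a$. ∎

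## 6. The largest intertwined coideal

Let $\mathcal C$ be the sum of all right coideals whose elements are intertwined by $K$. It is a right coideal subalgebra, and it contains $B$.

Let $\tilde U^-$ be generated by the $F_ik_i$, whose coproducts have the same form as those of the $E_i$. Following [Le, Ko], write

$$U=\bigoplus_{\lambda\in\mathfrak h}U_{(\lambda)},\qquad U_{(\lambda)}=U^+\tilde U^-k_\lambda.$$

Since $\Delta U_{(\lambda)}\subset U\otimes U_{(\lambda)}$, every right coideal is the sum of its intersections with the $U_{(\lambda)}$.

**Lemma 10.**

(a) If $x\in U^+$ and $xk_\lambda\in\mathcal C$, then $x\in U_X^+$.

(b) Let $0\ne u\in\mathcal C\cap U_{(\lambda)}$ and $n=-\deg\lambda$. Then $n\ge0$. The lowest-degree component of $u$ has degree exactly $-n$ and lies in $MU^-$.

*Proof.* (a) Call $x\in U^+$ *good* if $xk_\lambda\in\mathcal C$ for some $\lambda$. If $x$ is good, so is every $\partial_lx$, by the coideal property. So is $\partial_j'x$ for $j\in X$, because $[x,F_j]k_\lambda$ is a $q$-commutator of $xk_\lambda$ with $F_j\in\mathcal C$.

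Suppose some good $x$ has top degree $p\ge1$. Choose such an $x$, and a nonzero weight component $x_\beta$ of its top degree, with the height of $\beta$ minimal.

Suppose the height is at least $2$, and pick $l$ with $\partial_lx_\beta\ne0$. Minimality forces $\beta-\alpha_l\in Q_X$. Then $\partial_j'\partial_lx_\beta\ne0$ for some $j\in X$. So $\partial_j'x_\beta\ne0$, contradicting minimality.

Thus $\beta$ is simple and $p=1$. In $Kxk_\lambda=xk_\lambda K$, take the blocks $V_\nu\to W_\mu$ with $\deg\mu+\deg\nu=1$. This gives $x_1k_\lambda K^0=0$, where $x_1$ is the degree-one part of $x$. So $x_\beta$, a nonzero multiple of some $E_i$, kills $W$. This is impossible.

(b) Write $u=\sum u_{\beta,\beta'}$ with $u_{\beta,\beta'}\in U_\beta^+\tilde U^-_{-\beta'}k_\lambda$. Order the pairs that occur componentwise.

For a maximal pair, $\Delta u$ has the component $k_{\lambda+\beta+\beta'}\otimes u_{\beta,\beta'}$. So $\lambda+\beta+\beta'\in\mathfrak t$ by (4). Hence every pair satisfies $\deg\beta+\deg\beta'\le n$, with equality for maximal pairs. A pair attaining equality differs from a maximal one by elements of $Q_X$, so it also has $\lambda+\beta+\beta'\in\mathfrak t$.

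Choose $\beta'$ of maximal degree and, subject to that, of maximal height. Then choose $\beta$ so that $(\beta,\beta')$ is a maximal pair. Write

$$\sum_\gamma u_{\gamma,\beta'}=\sum_ax_ay_ak_\lambda,$$

where the $y_a$ form a basis of $\tilde U^-_{-\beta'}$ and $x_a\in U^+$. The component of $\Delta u$ in $U\otimes\tilde U^-_{-\beta'}k_\lambda$ is $\sum_a x_ak_{\lambda+\beta'}\otimes y_ak_\lambda$. So all $x_a$ are good.

By (a), $\deg\beta=0$, and hence $\deg\beta'=n$. The degree $-n$ component of $u$ is therefore nonzero. It comes from pairs with $\beta\in Q_X$ and $\lambda+\beta'\in\mathfrak t$, so it lies in $MU^-$. ∎

**Corollary 11.** $\mathcal C=B$.

*Proof.* Let $u\in\mathcal C$ have all degrees $\ge-n$, and induct on $n$. If $n<0$, then $u=0$ by Lemma 10(b). Otherwise its degree $-n$ component lies in $MU^-$. Replacing each $F_i$ in the $U^-$ factors by $B_i$ gives $b\in B$ such that $u-b$ has all degrees $>-n$. ∎

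## 7. Admissibility

For any datum, define operators on $U^+$ by

$$\nabla_i(y)=\partial_i'y+Z_i\,k_i^{-1}yk_i.$$

For $i\ne j$, let $o_{ij}$ be the constant term of $S_{ij}(\nabla_i,\nabla_j)1$. Put $\beta_{ij}=(1-a_{ij})\alpha_i+\alpha_j$.

**Lemma 12.** The datum of a solution $K$ has all $o_{ij}=0$.

*Proof.* Let $\beta=\beta_{ij}$ and $u=S_{ij}(B_i,B_j)\in\mathcal C$. Its component of degree $-\deg\beta$ is $S_{ij}(F_i,F_j)=0$. By Lemma 10(b), its component in $U_{(-\beta)}$ vanishes.

Modulo the left ideal $\sum_lUF_l$ we have, for $y\in U^+$,

$$B_l\,yk_\mu\equiv\nabla_l(y)k_{\mu-\alpha_l}-k_l\partial_l(y)k_\mu .$$

So the component of $u$ in $U^+k_{-\beta}$ is $(S_{ij}(\nabla_i,\nabla_j)1)k_{-\beta}$. It must be zero. ∎

**Lemma 13.** A datum is admissible if and only if all $o_{ij}$ vanish.

*Proof.* The operator $\nabla_l$ shifts weights by $-\alpha_l$ modulo $\mathfrak a$. So $o_{ij}=0$ unless $\beta=\beta_{ij}\in\mathfrak a$.

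Assume $\beta\in\mathfrak a$. Then $\beta\perp Q_X$, so $w_X\beta=\beta$ and $\tau\beta=\beta$. Since $(\beta,\alpha_i)>0$, we have $i\notin X$. There are three cases.

*Case 1: $\tau i\ne i$.* Then $j=\tau i$ and $a_{ij}=0$, and neither node is adjacent to $X$. This is the configuration of (A2). Here $Z_i=c_iE_j$ and $Z_j=c_jE_i$, so $o_{ij}=(c_j-c_i)/\eta_i$.

*Case 2: $\tau i=i$ and $j\in X$.* The condition $(\beta,\alpha_j)=0$ forces $a_{ij}=a_{ji}=-1$. Then $\theta\beta=-\beta$ means $\theta\alpha_i=-\alpha_i-\alpha_j$. This is the configuration excluded by (A1). Lemma 4(a) gives $\hat Z_i(ji)=0$. As $Z_i\neq0$, we get $o_{ij}=-[2]_{q_i}\hat Z_i(ij)\ne0$.

*Case 3: $\tau i=i$ and $j\notin X$.* Then $i,j\in I_{\rm ns}$. Put $m=-a_{ij}$, and write $q,c,s$ for $q_i,c_i,s_i$. We have

$$\nabla_iE_i^n=q^{-2n-1}c\,E_i^{n+1}+q^{-2n}s\,E_i^n+\frac{1+q^{-2}+\dots+q^{-2(n-1)}}{q-q^{-1}}E_i^{n-1}.$$

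The operator $\nabla_j$ occurs once in each monomial, so terms containing $E_j$ do not contribute. It therefore acts as $E_i^n\mapsto s_jq^{mn}E_i^n$.

Thus $o_{ij}$ is a sum over nonnegative paths $0=h_0,h_1,\dots,h_{m+1}=0$ with steps $0,\pm1$, weighted by the coefficients of $\nabla_i$:

$$o_{ij}=s_j\sum_h\operatorname{wt}(h)\sum_l(-1)^l{m+1\brack l}q^{mh_l}.$$

Reversing a path preserves its weight. For even $m$ it changes the sign of the inner sum, so $o_{ij}=0$.

Put $e=c/(q^2-1)$. For $m=1$ there are two paths, and

$$o_{ij}=s_j\big((2-[2])s^2+(2-q[2])e\big)=s_j\big((2-q-q^{-1})s^2-c\big).$$

For $m=3$ there are nine paths:

| $h_1h_2h_3$ | 000 | 100, 010, 001 | 110, 011 | 111 | 101 | 121 |
|---|---|---|---|---|---|---|
| weight | $s^4$ | $es^2$ | $q^{-2}es^2$ | $q^{-4}es^2$ | $e^2$ | $(q^{-2}+q^{-4})e^2$ |

The inner sum is $2-[4](q^{3h_1}+q^{3h_3})+{4\brack2}q^{3h_2}$. Adding the nine terms gives

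$$o_{ij}=s_j\big((2-q-q^{-1})s^2-c\big)\big((2-q^3-q^{-3})s^2-[3]^2c\big).$$

These are the expressions in (A3). ∎

## 8. Proof of Theorem 1

We use the recursion of [BW, BK], in the formulation without bar involutions of [AV]. The equations $\Upsilon B_i=\varphi(B_i)\Upsilon$ are equivalent to

$$\partial_i\Upsilon=Z_i'\Upsilon,\qquad\partial_i'\Upsilon=\Upsilon Z_i. \tag{9}$$

A component $\Upsilon_\beta$ with $\beta\in\mathfrak a$ that satisfies (9) commutes with $M$. Indeed, it commutes with $k_{\mathfrak t}$ and with $F_j$ for $j\in X$. In a finite-dimensional $U_{q_j}(\mathfrak{sl}_2)$-module, a weight-zero vector killed by $F_j$ is also killed by $E_j$. Apply this to $\operatorname{End}N$ for every $N$.

**Existence.** We solve (9) by induction on height, starting from $\Upsilon_0=1$ and $\Upsilon_{\alpha_i}=\eta_is_iE_i$. For $\beta$ of height at least $2$, put

$$A_i=(Z_i'\Upsilon)_{\beta-\alpha_i},\qquad A_i'=(\Upsilon Z_i)_{\beta-\alpha_i}.$$

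If $\beta\notin\mathfrak a$, these all vanish, and we take $\Upsilon_\beta=0$.

In general, (F3), Lemma 4(b) and the induction hypothesis give, in weight $\beta-\alpha_i-\alpha_j$,

$$\partial_j'(Z_i'\Upsilon)-\partial_i(\Upsilon Z_j)=k_i^{-1}(m_{ij}\Upsilon-\Upsilon m_{ij})k_j=0.$$

So $\partial_j'A_i=\partial_iA_j'$. There is therefore a linear form $\ell$ on words of weight $\beta$ with both $\ell(iw)=\hat A_i(w)$ and $\ell(wj)=\widehat{A_j'}(w)$.

The form $\ell$ kills $wS_{ij}w'$ whenever one of the words $w,w'$ is nonempty. In lower heights $\partial_l'(\Upsilon y)=\Upsilon\nabla_l(y)$, so $\ell(i_1\cdots i_n)$ is the constant term of $\nabla_{i_1}\cdots\nabla_{i_n}1$. Hence $\ell(S_{ij})=o_{ij}=0$ when $\beta=\beta_{ij}$, by Lemma 13.

By (F3), $\ell=\hat\Upsilon_\beta$ for some $\Upsilon_\beta\in U_\beta^+$, and this element satisfies (9). Uniqueness follows from Lemma 5.

**The coproduct.** We claim that

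$$\Delta\Upsilon=R_\theta^{-1}\,\Upsilon_2\,(\varphi\otimes1)(R)\,\Upsilon_1. \tag{10}$$

Let $b\in B$, so that $\Delta b\in B\otimes U$. Conjugating by the four factors in turn, from right to left, sends

$$\Delta b\mapsto(\varphi\otimes1)\Delta b\mapsto(\varphi\otimes1)\Delta^{\rm op}b\mapsto(\varphi\otimes\varphi)\Delta^{\rm op}b\mapsto\Delta\varphi(b).$$

The last step is (3). Moreover, $(\varphi\otimes1)(R)$ is $R_\theta$ plus terms of positive total degree. Lemma 5, applied to tensor products of modules, proves (10).

The automorphism $\operatorname{Ad}t_I$ has the form of $\omega$, so (1) gives $\Delta t_I=(t_I\otimes t_I)R=R_{21}(t_I\otimes t_I)$. Also $\operatorname{Ad}(\chi t_It)\circ\varphi=\sigma$, which gives $\mathcal Kb=\sigma(b)\mathcal K$. Combining these two identities with (1) and (10) gives (2). ∎

## 9. Proofs of Theorems 2 and 3

**Theorem 2.** Substituting (2) into $R\,\Delta\mathcal K=\Delta^{\rm op}\mathcal K\,R$ shows that $\mathcal K_{\mathcal D}:V\to V^\sigma$ solves (RE). So does its composite with a module isomorphism.

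Conversely, let $K$ be an invertible solution. Propositions 8 and 9 give a datum $\mathcal D$, which is admissible by Lemmas 12 and 13. They also give $K=JtY$ with $Yb=\varphi(b)Y$ for $b\in B$. By Lemma 5, $Y=\Upsilon|_V$. Thus

$$K=A\,\mathcal K_{\mathcal D}|_V,\qquad A=J(\chi t_I)^{-1}.$$

Since $Ju=\omega(u)J$, we have $A\sigma(u)=uA$. So $A:V^\sigma\to W$ is a module isomorphism.

For uniqueness, suppose $K=A\,\mathcal K_{\mathcal D}|_V$. Then $K=Jt\Upsilon$ with $J=A\chi t_I$, and its weights lie in the $(-1)$-eigenspace of $\theta$. The blocks $V_\nu\to W_\mu$ of $K$ with $\deg\mu+\deg\nu=0$ form the invertible map $Jt$. Their weights $\theta\nu-\nu$ span that eigenspace.

So $\theta$ is the involution attached to $K$ in §4. It determines $X$, $\tau$ and $K^0=Jt$. These determine $J$ and $\Upsilon|_V$, hence $c$ and $s$. Thus $\mathcal D$ is the datum constructed from $K$. ∎

**Theorem 3(a).** Let $\mathcal K$ satisfy (2) with a diagram automorphism $\sigma'$. Let $\mathcal D$ be the datum of its restriction to a faithful module $V$.

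For any module $N$, apply Theorem 2 to $V\oplus N$. The resulting map $A$ preserves both summands, so by uniqueness on $V$ the datum is again $\mathcal D$. Hence $\zeta=\mathcal K\mathcal K_{\mathcal D}^{-1}$ is a module isomorphism $N^\sigma\to N^{\sigma'}$ for every $N$.

It follows that $\sigma'=\sigma$ and that $\zeta$ is central. By (2), $\Delta\zeta=\zeta\otimes\zeta$, so $\zeta$ is a character of $P/Q$. Conversely, every $\zeta\mathcal K_{\mathcal D}$ satisfies (2).

**Theorem 3(b).** Maximality is Corollary 11, applied to $\mathcal K_{\mathcal D}|_V$. By (F1),

$$(\Delta\otimes1)\mathbb T=R_{32}\mathbb T_{13}R_{23},$$

so the charges span a right coideal. They are intertwined by the reflection equation, so they lie in $B_{\mathcal D}$.

For the reverse inclusion, take $V$ irreducible with regular highest weight and highest weight vector $v$. By (7), the part of $(K_2^0)^{-1}\mathbb T$ of auxiliary degree $0$ is $G\,\Xi_X$. For $j\in X$, its entry from $v$ to $F_jv$ is a nonzero multiple of an element of $k_{\mathfrak t}E_j$. Its entry from $F_jv$ to $v$ is a nonzero multiple of an element of $k_{\mathfrak t}F_j$.

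So the algebra generated by the charges and $k_{\mathfrak t}$ contains $M$. By (7) it contains the entries of $\mathbb B$, and by (8) it contains every $B_i$. ∎
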